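\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dbar}{\bar\partial}

\title{Translation surfaces uniformly bilipschitz to hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every closed hyperbolic surface with systole and spectral gap bounded below carries a holomorphic $1$-form whose flat metric is bilipschitz to the hyperbolic metric, with a constant independent of the genus. The gap may even be exponentially small in the systole. Such a surface is also uniformly bilipschitz to a square-tiled surface with $O(g)$ squares. For quadratic differentials no spectral hypothesis is needed, while for $1$-forms it cannot simply be dropped. The proof combines Donaldson's transversality scheme with the recent solution of the Koml\'os conjecture.
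\end{abstract}

\section{Introduction}

A closed Riemann surface $X$ of genus $g\ge2$ has one hyperbolic metric and many flat cone metrics. Each nonzero holomorphic $1$-form makes $X$ a \emph{translation surface}, and each nonzero holomorphic quadratic differential makes it a \emph{half-translation surface}. Dozier \cite{doz26} recently found translation surfaces of genus $g$ and area $g$ with systole of order $\log g$. He compares the two kinds of metric on one fixed surface and lifts the comparison to covers. This raises the question of how much of large genus hyperbolic geometry can be reproduced by translation surfaces. We prove a comparison that needs no common base surface and keeps the complex structure of $X$.

Write $\sys(X)$ for the hyperbolic systole and $\lambda_1(X)$ for the first positive Laplace eigenvalue. Call $X$ \emph{$\epsilon$-thick} if $\sys(X)\ge\epsilon$. For a holomorphic $k$-differential $\phi$, with $k\in\{1,2\}$, let $|\phi|(x)$ be its pointwise hyperbolic norm. The flat length element is $|\phi|^{1/k}$ times the hyperbolic one.

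\begin{thm}\label{thm:abelian}
For every $\epsilon\in(0,1]$ there is a constant $L$ with the following property. Let $X$ be an $\epsilon$-thick closed hyperbolic surface, of any genus $g$, satisfying at least one of:
\begin{enumerate}[(a)]
\item $\lambda_1(X)\ge \epsilon\, e^{-\sys(X)/3}$;
\item no ball of radius $1/\epsilon$ in $X$ is homeomorphic to a planar domain.
\end{enumerate}
Then $X$ carries a holomorphic $1$-form $\phi$ of flat area $g$ such that:
\begin{enumerate}[(i)]
\item the zeros of $\phi$ are simple and at hyperbolic distance at least $1/L$ from each other, and if $Z$ is the zero set then
\[
L^{-1}\min\{1,d(x,Z)\}\le|\phi|(x)\le L\min\{1,d(x,Z)\}\qquad\text{for all }x\in X;
\]
\item there is an $L$-bilipschitz homeomorphism, isotopic to the identity, from the hyperbolic metric to the flat metric of $\phi$.
\end{enumerate}
\end{thm}

By (ii), the flat and hyperbolic lengths of every free homotopy class agree up to the factor $L$. The diameter, the Cheeger constant and every Laplace eigenvalue are comparable as well. In particular, \emph{every} surface with $\sys(X)\ge c\log g$ and $\lambda_1(X)\ge g^{-c/3}$ underlies a translation surface of area $g$ and systole at least $(c/L)\log g$. Here $L$ is an absolute constant once $c\log g\ge1$.

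\begin{thm}\label{thm:quadratic}
For every $\epsilon\in(0,1]$ there is a constant $L$ such that every $\epsilon$-thick closed hyperbolic surface, of any genus $g$, carries a holomorphic quadratic differential $\phi$ of flat area $g$ satisfying (i) and (ii).
\end{thm}

Thickness is necessary in both theorems (Remark \ref{rmk:thin}). For $1$-forms it is not sufficient (Remark \ref{rmk:cantor}), so the difference between the two statements is real.

If the complex structure may move by a bounded amount, the translation surface can be taken to be square-tiled.

\begin{cor}\label{cor:origami}
Under the hypotheses of Theorem \ref{thm:abelian}, $X$ is $L'$-bilipschitz to a translation surface in $\mathcal H(1,\dots,1)$ tiled by at most $L'g$ unit squares, where $L'$ depends only on $\epsilon$.
\end{cor}

The number of squares has optimal order, since any such tiling has at least $4g-4$ squares.

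\begin{rmk}
These results apply to typical surfaces. Mirzakhani \cite{mir13} showed that, as $g\to\infty$, a Weil--Petersson random surface has $\lambda_1\ge0.002$ with probability tending to one, and is $\epsilon$-thick with probability $1-O(\epsilon^2)$. So for each $\delta>0$ there are $L,L'$ such that, in all large genera, the conclusions of Theorem \ref{thm:abelian} and Corollary \ref{cor:origami} hold with probability at least $1-\delta$.
\end{rmk}

\paragraph{Previous work.}
Hyperbolic surfaces with logarithmic systole go back to Brooks \cite{bro88} and Buser--Sarnak \cite{bs94}. For explicit bounds in every large genus, see Katz--Sabourau \cite{ks25} and Cai \cite{cai26}. The problem for translation surfaces was posed in \cite{chmw24}, studied in \cite{bmm26}, and solved up to constants in \cite{doz26}. We do not optimize those constants here.

Rafi \cite{raf07} compares flat and hyperbolic lengths for all quadratic differentials, with constants that depend on the topology. Genus-independent models of thick surfaces by triangulations appear in Fletcher--Kahn--Markovi\'c \cite{fkm13} and Vasudevan \cite{vas21}. Those models need not have trivial holonomy, and they change the complex structure.

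Our analytic argument adapts Donaldson's construction of quantitatively transverse sections \cite{don96}; see Hedenmalm--Xie \cite{hx26} for a recent treatment on curves. That theory concerns high powers of a line bundle, where peak sections decay very fast. Discrepancy theory was used for a related purpose, the construction of flat Littlewood polynomials, in \cite{bbmst20}. Convergence of the Bergman kernel under a spectral gap is due to Rhodes \cite{rho93}, and can fail without one \cite{ohs10}; see also Chen \cite{che15}. Section \ref{sec:bergman} is in the spirit of those papers.

\paragraph{Summary of proof.}
We look for $\phi$ with $|\phi|$ bounded above and $|\phi|+|\nabla\phi|$ bounded below. Following Donaldson, we add peak differentials in finitely many rounds, each round repairing a sparse set of discs. The obstacle is that peak $1$-forms are not uniformly integrable. Already on the hyperbolic plane they decay like $e^{-d}$, while area grows like $e^d$. So their interactions cannot be summed in absolute value. Instead we make each local repair work with either sign, and choose all the signs of a round by the Koml\'os theorem \cite{gfl26}. This uses only $L^2$ bounds (Section \ref{sec:transverse}). Section \ref{sec:bergman} shows that peak differentials exist, and Section \ref{sec:flat} deduces the geometric statements.

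\section{Surfaces with Bergman density bounded below}\label{sec:transverse}

Fix $k\in\{1,2\}$. Here ``differential'' means holomorphic $k$-differential, and $\|\cdot\|$ is the hyperbolic $L^2$ norm. The \emph{Bergman density} of $X$ is
\[
B_k(x)=\sup_{\phi\ne0}\frac{|\phi|(x)^2}{\|\phi\|^2}.
\]
We first prove a conditional result.

\begin{prop}\label{prop:transverse}
For all $\epsilon\in(0,1]$ and $b>0$ there is a constant $A$ such that, if $X$ is $\epsilon$-thick and $B_k\ge b$ everywhere, then some differential $\phi$ satisfies
\begin{equation}\label{eq:transverse}
|\phi|\le A\qquad\text{and}\qquad|\phi|+|\nabla\phi|\ge1/A\qquad\text{on all of }X.
\end{equation}
\end{prop}

The main outside input is the following theorem of Guo, Fang and Lu. An elementary proof, with a different absolute constant, is given in \cite{kl26}; any absolute constant would do for us.

\begin{thm}[{\cite[Theorem 1.1]{gfl26}}]\label{thm:komlos}
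If $v_1,\dots,v_n\in\mathbb R^m$ have Euclidean norm at most $1$, there are signs $e_i\in\{\pm1\}$ with $\|\sum_i e_iv_i\|_\infty<3\sqrt{2\pi}$.
\end{thm}

We use it in this form: finitely many complex sequences of $\ell^2$ norm at most $\sqrt2$ have a signed sum of $\ell^\infty$ norm at most $16$. To see this, separate real and imaginary parts and apply the theorem to the first $m$ coordinates. Some choice of signs then works for infinitely many $m$.

\paragraph{Charts and peak differentials.}
Let $\D$ be the Poincar\'e disc and let $\Delta_r=\{|z|<r\}\subset\C$. For $x\in X$ choose a covering $\pi_x:\D\to X$ with $\pi_x(0)=x$. It is injective on $\Delta_{\tanh(\epsilon/4)}$.

Since $B_k(x)\ge b$, there is a differential $p_x$ with $\pi_x^*p_x=F(z)\,dz^k$, $F(0)=1$ and $\|p_x\|\le C(b)$. By the mean value inequality, $F$ is uniformly bounded on $\Delta_{\tanh(\epsilon/8)}$. So there is $\rho=\rho(\epsilon,b)$, with $4\rho<\tanh(\epsilon/8)$, such that $|F-1|\le1/2$ on $\Delta_{4\rho}$.

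The set $\pi_x(\Delta_\rho)$ is a metric ball, of radius $r_0$ say. Choose a maximal $r_0$-separated set $\{x_i\}_{i\in I}$, and put $p_i=p_{x_i}$. The balls $\pi_{x_i}(\Delta_\rho)$ cover $X$, and $|I|\ge2$. By comparison of areas, the balls $\pi_{x_i}(\Delta_{4\rho})$ have uniformly bounded multiplicity.

For a differential $\phi$ with $\pi_{x_i}^*\phi=F\,dz^k$, define
\[
\phi^i(z)=F(\rho z)=\sum_{n\ge0}c_{i,n}(\phi)\Big(\frac z3\Big)^n,\qquad
\|\phi\|_i=\max_{\overline\Delta_2}|\phi^i|,\qquad
\|\phi\|_*=\max_{i}\|\phi\|_i.
\]
Then $\sum_n|c_{i,n}(\phi)|^2\le\int_{\Delta_4}|\phi^i|^2$. Summing over $i$ and using the bounded multiplicity, we get a constant $M=M(\epsilon,b)$ such that
\begin{equation}\label{eq:bessel}
\sum_{j\in I}\sum_{n\ge0}|c_{j,n}(p_i)|^2\le M^2\qquad\text{for every }i.
\end{equation}
We also have
\begin{equation}\label{eq:local}
\|\phi\|_i\le3\sup_n|c_{i,n}(\phi)|,\qquad p_i^i(0)=1,\qquad |p_i^i-1|\le\tfrac12\ \text{ on }\Delta_4.
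\end{equation}
Inequality \eqref{eq:bessel} is all that we will know about $p_i$ away from $x_i$.

The discs repaired in one round are chosen to interact weakly, rather than to be far apart. The next lemma is known; its proof is as in \cite{alss21}.

\begin{lemma}\label{lem:paving}
Let $w_{ij}\ge0$ be given for $i\ne j$ in $I$, with $\sum_{j\ne i}w_{ij}\le W$ for all $i$, where $W>0$. For each $N$, the set $I$ can be partitioned into $N$ classes, some possibly empty, so that for every class $J$ and every $i\in J$,
\[
\sum_{j\in J\setminus\{i\}}w_{ij}\le4W/N.
\]
\end{lemma}

\begin{proof}
Increase the $w_{ij}$ so that all are positive and every row sums to $2W$. By Perron--Frobenius there are $\mu_i>0$ with $\sum_{j\ne i}\mu_jw_{ji}=2W\mu_i$. The symmetric weights $s_{ij}=\mu_iw_{ij}+\mu_jw_{ji}$ then have row sums $4W\mu_i$. Take a partition minimizing the total $s$-weight of pairs lying in a common class. Moving $i$ to another class cannot lower this total. So the $s$-weight from $i$ to its own class is at most $4W\mu_i/N$. Now divide by $\mu_i$.
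\end{proof}

A \emph{margin} is a real function $m$, defined on functions holomorphic near $\overline\Delta_2$, such that $|m(f)-m(h)|\le\max_{\overline\Delta_2}|f-h|$. We will use
\[
m_0(f)=|f(0)|\qquad\text{and}\qquad m_1(f)=\tfrac12\min_{\overline\Delta_1}\big(|f|+|f'|\big).
\]
The second is a margin by Cauchy's estimate.

\begin{lemma}\label{lem:global}
For $\delta,\tau\in(0,1]$ there is $\eta=\eta(\delta,\tau,M)>0$ with the following property. Let $m$ be a margin and $\phi$ a differential. Suppose that whenever $\|\psi-\phi\|_*\le\delta$, $i\in I$ and $0<\sigma\le\delta$, there is $\zeta\in\C$ with
\begin{equation}\label{eq:repair}
|\zeta|\le\sigma,\qquad m(\psi^i+\zeta p_i^i)\ge\tau\sigma,\qquad m(\psi^i-\zeta p_i^i)\ge\tau\sigma.
\end{equation}
Then there is a differential $\psi$ with $\|\psi-\phi\|_*\le\delta$ and $m(\psi^i)\ge\eta$ for all $i$.
\end{lemma}

\begin{proof}
Put $\theta=\tau/96$ and choose $N$ with $4M^2/N\le\theta^2$. Apply Lemma \ref{lem:paving} to $w_{ij}=\sum_n|c_{j,n}(p_i)|^2$, with $W=M^2$, to get classes $J_1,\dots,J_N$.

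We first describe one round. Let $J$ be a class, and suppose $\|\psi-\phi\|_*\le\delta$ and $0<\sigma\le\delta$. For each $i\in J$ choose $\zeta_i$ as in \eqref{eq:repair}. Define a sequence $v_i$, indexed by pairs $(j,n)$, by
\[
v_i(j,n)=
\begin{cases}
\zeta_i\,c_{j,n}(p_i)/(M\sigma)&\text{if }j\notin J,\\
\zeta_i\,c_{j,n}(p_i)/(\theta\sigma)&\text{if }j\in J\setminus\{i\},\\
0&\text{if }j=i.
\end{cases}
\]
By \eqref{eq:bessel} and the choice of partition, $v_i$ has $\ell^2$ norm at most $\sqrt2$. Choose signs $e_i$ with $\|\sum_{i\in J}e_iv_i\|_\infty\le16$, and put $h=\sum_{i\in J}e_i\zeta_ip_i$. By \eqref{eq:local},
\[
\|h\|_j\le48M\sigma\quad(j\notin J),\qquad
\|h-e_j\zeta_jp_j\|_j\le48\theta\sigma=\frac{\tau\sigma}2\quad(j\in J).
\]
Set $D=48M+2$. Since \eqref{eq:repair} holds for both signs, and $\|\zeta_jp_j\|_j\le3\sigma/2$, we obtain
\begin{equation}\label{eq:round}
\|h\|_*\le D\sigma\qquad\text{and}\qquad m\big((\psi+h)^j\big)\ge\frac{\tau\sigma}{2}\quad\text{for all }j\in J.
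\end{equation}

Now start from $\psi=\phi$ and perform rounds for $J_1,\dots,J_N$ in order, replacing $\psi$ by $\psi+h$ each time. Use the amplitudes
\[
\sigma_1=\frac{\delta}{2D},\qquad\sigma_{s+1}=\frac{\tau\sigma_s}{8D}.
\]
The total change is at most $2D\sigma_1=\delta$, so every round is permitted. The rounds after the $s$th change $\psi$ by at most $2D\sigma_{s+1}=\tau\sigma_s/4$. By \eqref{eq:round}, the final margin at each $j\in J_s$ is at least $\tau\sigma_s/4$. Take $\eta=\tau\sigma_N/4$.
\end{proof}

It matters that $\tau$ does not depend on $\sigma$, because the number of rounds depends on $\tau$. To get this for $m_1$, we use the following Sard-type estimate.

\begin{lemma}\label{lem:sard}
For $a>0$ there are $n,C\ge1$ with the following property. Let $u$ be holomorphic on $\Delta_2$, with $|u|\le4$ and $\max_{\overline\Delta_1}|u'|\ge a$. Then there is a set $E\subset\C$ of at most $n$ points such that
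\[
\dist(u(z),E)\le C|u'(z)|\qquad\text{for all }z\in\overline\Delta_1.
\]
\end{lemma}

\begin{proof}
These functions form a compact family containing no constant function. By Hurwitz's theorem there is $n=n(a)$ such that $u'$ has fewer than $n$ zeros $z_l$ in $\overline\Delta_{3/2}$, counted with multiplicity. Write $u'=Pq$ with $P=\prod_l(z-z_l)$.

On $|z|=7/4$ we have $|u'|\le16$ and $|P|\ge4^{-n}$. So $|q|\le16\cdot4^n$ on $\overline\Delta_{7/4}$. Also $\max_{\overline\Delta_1}|q|\ge3^{-n}a$, and $q$ has no zeros in $\Delta_{3/2}$. Harnack's inequality for $\log(16\cdot4^n/|q|)$ gives $C_1=C_1(a)$ with $C_1^{-1}\le|q|\le C_1$ on $\overline\Delta_{5/4}$.

Let $E$ consist of $u(0)$ and the values $u(z_l)$, and let $z\in\overline\Delta_1$. If no $z_l$ is within $1/4$ of $z$, then $|u'(z)|\ge4^{-n}/C_1$, while $|u(z)-u(0)|\le8$. Otherwise let $z_1$ be a zero nearest to $z$. Every $y$ on the segment $[z,z_1]$ lies in $\overline\Delta_{5/4}$ and satisfies $|y-z_l|\le2|z-z_l|$ for all $l$. Hence $|u'(y)|\le2^nC_1^2|u'(z)|$. Integrating along the segment gives $|u(z)-u(z_1)|\le2^nC_1^2|u'(z)|$.
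\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transverse}]
We apply Lemma \ref{lem:global} twice. First take $m=m_0$, $\phi=0$ and $\delta=\tau=1$. Condition \eqref{eq:repair} holds for any $\zeta$ of modulus $\sigma$ perpendicular to $\psi^i(0)$. This gives a differential $\phi_0$, and $\eta_0\in(0,1]$ depending only on $M$, with
\[
\|\phi_0\|_*\le1,\qquad|\phi_0^i(0)|\ge\eta_0\quad\text{for all }i.
\]

Next take $m=m_1$, $\phi=\phi_0$ and $\delta=\eta_0/4$. To verify \eqref{eq:repair}, fix $\psi,i,\sigma$, and write $p=p_i^i$ and $u=\psi^i/p$. Then $|u|\le4$ on $\Delta_2$ and $|u(0)|\ge3\eta_0/4$. Let $n,C$ be the constants of Lemma \ref{lem:sard} for $a=\eta_0/4$. We claim that for some $\zeta$ with $|\zeta|\le\sigma$, and for both signs,
\begin{equation}\label{eq:u}
|u\pm\zeta|+|u'|\ge\frac{\sigma}{2C\sqrt n}\qquad\text{on }\overline\Delta_1.
\end{equation}
If $|u'|<a$ on $\overline\Delta_1$, then $|u|\ge\eta_0/2\ge\sigma$ there, and $\zeta=0$ works. Otherwise Lemma \ref{lem:sard} gives a set $E$. The discs of radius $\sigma/(2\sqrt n)$ about the points of $E\cup(-E)$ have total area at most $\pi\sigma^2/2$. So we can choose $\zeta\in\Delta_\sigma$ outside all of them. For $z\in\overline\Delta_1$,
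\[
\frac{\sigma}{2\sqrt n}\le\dist(\mp\zeta,E)\le|u(z)\pm\zeta|+C|u'(z)|,
\]
which proves the claim.

Put $G=\psi^i\pm\zeta p=p\,(u\pm\zeta)$. On $\overline\Delta_1$ we have $|p|\ge1/2$ and $|p'|\le1/2$, so $|u\pm\zeta|+|u'|\le4(|G|+|G'|)$. Thus \eqref{eq:u} gives \eqref{eq:repair} with $\tau=1/(16C\sqrt n)$.

Lemma \ref{lem:global} now yields $\phi$ with $\|\phi\|_*\le2$ and $m_1(\phi^i)\ge\eta$ for all $i$, where $\eta$ depends only on $\epsilon$ and $b$. In each chart, $|\phi|$ is comparable to $|\phi^i|$, and $|\phi|+|\nabla\phi|$ is comparable to $|\phi^i|+|(\phi^i)'|$, with constants depending only on $\rho$. Since the balls $\pi_{x_i}(\Delta_\rho)$ cover $X$, this proves \eqref{eq:transverse}.
\end{proof}

\section{Bounding the Bergman density}\label{sec:bergman}

We now verify the hypothesis of Proposition \ref{prop:transverse}.

\begin{prop}\label{prop:bergman}
For each $\epsilon\in(0,1]$ there is $b>0$ such that every $\epsilon$-thick $X$ has $B_2\ge b$ everywhere. If $X$ also satisfies (a) or (b), then $B_1\ge b$ everywhere.
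\end{prop}

We treat large systole first.

\begin{lemma}\label{lem:large}
There are absolute constants $C_0,b_0>0$ such that $B_1\ge b_0$ everywhere on $X$ whenever $\sys(X)\ge4$ and $\lambda_1(X)\,e^{\sys(X)/2}\ge C_0$.
\end{lemma}

\begin{proof}
Let $r=\sys(X)/2$. The ball $B(x,r)$ is embedded, and $\pi_x$ gives a coordinate $z$ on it. Choose a cutoff $\chi$ supported in this ball, equal to $1$ on $B(x,r-1)$, with $|d\chi|\le2$. Put $\alpha=\chi\,dz$. At distance $t$ from $x$, the norm of $dz$ is comparable to $e^{-t}$. Hence $\|\alpha\|\le C$ and $\|d\alpha\|\le Ce^{-r/2}$, where $C$ denotes absolute constants.

By Hodge theory there is an orthogonal decomposition $\alpha=\omega+\partial v$, with $\omega$ holomorphic and $v$ of mean zero. Using Stokes' theorem and $\|dv\|^2=2\|\partial v\|^2$, we get
\[
\|\partial v\|^2=\langle\alpha,\partial v\rangle\le C\|d\alpha\|\,\|v\|\le Ce^{-r/2}\lambda_1^{-1/2}\|\partial v\|.
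\]
So $\|\partial v\|\le CC_0^{-1/2}$. The form $\partial v=\alpha-\omega$ is holomorphic on $B(x,1)$, and therefore $|\partial v|(x)\le CC_0^{-1/2}$. For $C_0$ large this gives $|\omega|(x)\ge\frac12|dz|(x)$, while $\|\omega\|\le\|\alpha\|\le C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bergman}]
Under (a) we have $\lambda_1e^{\sys(X)/2}\ge\epsilon e^{\sys(X)/6}$. So Lemma \ref{lem:large} applies once $\sys(X)$ exceeds some $s_0(\epsilon)$. For smaller systole, (a) gives $\lambda_1\ge\lambda:=\epsilon e^{-s_0/3}$. Thus if the proposition fails, there are pointed $\epsilon$-thick surfaces $(X_n,x_n)$ with $B_k(x_n)\to0$, all in one of the following cases:
\begin{enumerate}[(1)]
\item $k=1$ and $\lambda_1(X_n)\ge\lambda$;
\item $k=1$ and $X_n$ satisfies (b);
\item $k=2$.
\end{enumerate}
We will find a limit surface carrying a meromorphic section of $K^{1-k}$ with a single simple pole, where $K$ is the canonical bundle. We then rule this out in each case.

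Use the coordinate $z$ given by $\pi_{x_n}$. Fix a cutoff $\chi$ supported in $\Delta_{\tanh(\epsilon/4)}$ and equal to $1$ near $0$. Let $s_n=\chi z^{-1}dz^{1-k}$. Away from $x_n$ put $\beta_n=\dbar s_n$, and extend $\beta_n$ by zero at $x_n$. This is a smooth $K^{1-k}$-valued $(0,1)$-form of bounded norm. Take its Hodge decomposition
\[
\beta_n=\dbar u_n+h_n,\qquad h_n\text{ harmonic}.
\]
By Serre duality, $\|h_n\|$ is a fixed multiple of the supremum of $|\int\beta_n\wedge\phi|$ over holomorphic $k$-differentials of norm one. By Stokes' theorem, $|\int\beta_n\wedge\phi|$ is a fixed multiple of $|\phi|(x_n)$. Hence $\|h_n\|\le C B_k(x_n)^{1/2}\to0$. The section $f_n=s_n-u_n$ satisfies $\dbar f_n=h_n$ away from $x_n$, and $\|\dbar u_n\|\le\|\beta_n\|\le C$.

When $k=1$, the functions $u_n$ are determined up to constants, and $\|du_n\|\le C$. In case (1) choose $u_n$ of mean zero, so that $\|u_n\|\le C$ by the spectral gap. In case (2) choose $u_n$ of mean zero on $B(x_n,\epsilon/2)$. In case (3) the bundle $K^{-1}$ has constant negative curvature, so the Bochner--Kodaira identity gives $\|u_n\|\le C\|\dbar u_n\|\le C$.

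Write $X_n=\D/\Gamma_n$, with $0$ lying over $x_n$. After passing to a subsequence, $\Gamma_n$ converges geometrically to a group $\Gamma$. The quotient $Y=\D/\Gamma$ is a complete $\epsilon$-thick hyperbolic surface, possibly noncompact, with base point $y$. The lifts of $u_n$ to $\D$ are locally bounded in $L^2$; in case (2) this follows from the Poincar\'e inequality on discs. The lifts of $\beta_n$ converge smoothly, and those of the harmonic forms $h_n$ tend smoothly to zero. By elliptic estimates, a subsequence of the lifts of $u_n$ converges smoothly on compact sets. The limit is $\Gamma$-invariant. So the $f_n$ converge to a meromorphic section $f$ of $K_Y^{1-k}$ whose only pole is a simple pole at $y$.

In cases (1) and (3), Fatou's lemma shows that $f$ is square integrable outside a neighborhood of $y$. The mean value inequality on balls of radius $\epsilon/2$ then shows that $\{|f|\ge t\}$, with $y$ included, is compact for every $t>0$.

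\emph{Case (1).} The map $f:f^{-1}(\widehat\C\setminus\{0\})\to\widehat\C\setminus\{0\}$ is proper. It has degree one, because $\infty$ has a single simple preimage. Its inverse is a nonconstant holomorphic map from a copy of $\C$ to the hyperbolic surface $Y$. This contradicts Liouville's theorem.

\emph{Case (2).} Each $f_n$ is a smooth map $X_n\to\widehat\C$ of degree one, since $\infty$ is a regular value with one, positively oriented, preimage. For the spherical metric on the target, the negative part of its Jacobian $J_n$ is at most $C|h_n|^2$. Hence for every disc $V\subset\widehat\C$,
\begin{equation}\label{eq:degree}
\int_{f_n^{-1}(V)}|J_n|\le\area(V)+C\|h_n\|^2.
\end{equation}
Suppose $f$ is not injective. Since it is an open map, two disjoint discs in $Y$ map biholomorphically onto the same disc. Then $f_n$ covers a fixed smaller disc $V$ at least twice for all large $n$, contradicting \eqref{eq:degree}. So $f$ is injective and $Y$ is planar. But for large $n$ the ball $B(x_n,1/\epsilon)$ embeds in $Y$, contradicting (b).

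\emph{Case (3).} Away from the zeros and the pole of $f$, the curvature of $K^{-1}$ gives $\Delta\log|f|=1$, where $\Delta$ is the Laplace--Beltrami operator. For a regular value $t>0$ let $\Omega_t=\{|f|>t\}$. This set is relatively compact, and it contains the pole and no zero. Green's formula, with outward normal $\nu$, gives
\[
\area(\Omega_t)-2\pi=\int_{\partial\Omega_t}\partial_\nu\log|f|\le0.
\]
Letting $t\to0$ we get $\area(Y)\le2\pi$. But $Y$ has area at least $4\pi$ if it is closed. If it is not closed, it has infinite area because it is thick.
\end{proof}

\section{From differentials to flat metrics}\label{sec:flat}

\begin{proof}[Proof of Theorems \ref{thm:abelian} and \ref{thm:quadratic}]
Propositions \ref{prop:transverse} and \ref{prop:bergman} give a differential $\phi$ satisfying \eqref{eq:transverse}, with $A$ depending only on $\epsilon$. All constants below depend only on $\epsilon$.

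For $x\in X$ write $\pi_x^*\phi=F(z)\,dz^k$. By \eqref{eq:transverse} and Cauchy's estimates, $F$ and its first two derivatives are bounded on $\Delta_{1/2}$, and $|F(0)|+|F'(0)|$ is bounded below. If $x$ is a zero, then $F(z)=z\,a(z)$, with $|a|$ bounded above and below on a disc of definite radius. So the zeros are simple and uniformly separated, and $|\phi|$ is comparable to $d(\cdot,Z)$ near each of them. If $|\phi|(x)$ is sufficiently small, then $|F'(0)|$ is bounded below, and Rouch\'e's theorem gives a zero within distance $C|\phi|(x)$ of $x$. This proves (i).

For (ii) we use the radial stretch of \cite[Lemma 2.2]{doz26}, now with uniform bounds. Put $\gamma=1+1/k$. Near a zero define a coordinate $w$ by
\[
w^\gamma=\gamma\int_0^z\big(t\,a(t)\big)^{1/k}dt,
\]
so that $\phi=w\,dw^k$. The integral is $z^\gamma$ times a holomorphic function that is bounded above and below near $0$, uniformly. So there is a uniform $r>0$ such that the discs $\{|w|\le r\}$ about the zeros are embedded and disjoint, and the hyperbolic metric on them is comparable to $|dw|$. On such a disc the flat metric is $ds^2+\gamma^2s^2d\vartheta^2$, where $s=|w|^\gamma/\gamma$ and $\vartheta=\arg w$.

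Define $H$ on each of these discs by
\[
H(te^{i\vartheta})=r\,(t/r)^{1/\gamma}e^{i\vartheta},
\]
and let $H$ be the identity elsewhere. It is a homeomorphism isotopic to the identity. On each disc it pulls the flat metric back to
\[
r^{2\gamma-2}\big(\gamma^{-2}dt^2+t^2d\vartheta^2\big),
\]
which is comparable to the hyperbolic metric. Outside the discs the two metrics are comparable by (i). So $H$ is uniformly bilipschitz.

In particular the flat area is comparable to $4\pi(g-1)$. Rescaling $\phi$ to have area $g$ therefore changes only the constants.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:origami}]
Let $S$ be the translation surface given by Theorem \ref{thm:abelian}. There is $\delta=\delta(\epsilon)>0$ such that $S$ has systole at least $\delta$ and its cone points are $\delta$-separated. Extend the cone points to a maximal $\delta$-separated set, and take a Delaunay triangulation with this vertex set \cite[Section 4]{ms91}.

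Each triangle is Euclidean, with circumradius at most $\delta$. Each edge has length at least $\delta$, since it either joins distinct vertices or is a geodesic loop, which is not contractible. So, after scaling by $1/\delta$, the triangles lie in a fixed compact family of nondegenerate triangles.

Scale $S$ by $N/\delta$, where $N$ is a large absolute constant. The real parts of the edge vectors sum to zero around each triangle, so they form a circulation on the dual graph. By the integrality theorem for circulations, there is an integer circulation differing from this one by at most $1$ on each edge. The same holds for the imaginary parts. We obtain new edge vectors in $\Z[i]$ that still close up around each triangle.

For $N$ large, all triangles stay nondegenerate along the linear interpolation from the old vectors to the new ones, and the affine maps from the old triangles to the new ones are $2$-bilipschitz. The cone angles vary continuously and are multiples of $2\pi$, so they do not change. The new surface therefore lies in $\mathcal H(1,\dots,1)$. All its relative periods lie in $\Z[i]$, so it is tiled by unit squares. Their number is its area, which is at most $4(N/\delta)^2g$.
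\end{proof}

We finish by examining the hypotheses.

\begin{rmk}\label{rmk:thin}
Property (i) forces a lower bound on $\sys(X)$ in terms of $L$. At a zero $x$ it gives $|\nabla\phi|(x)\ge1/L$. If a non-contractible loop through $x$ has small length $\ell$, then the lift of $\phi$ to $\D$ has two zeros within distance $\ell$. The Schwarz lemma then gives $|\nabla\phi|(x)\le CL\ell$. So the zeros lie where the injectivity radius is at least $c(L)>0$.

A very short closed geodesic therefore has a very wide collar on which $d(\cdot,Z)\ge1$. On this collar $\big|\log|\phi|\big|\le\log L$ and $\Delta\log|\phi|=-k$. Let $\mu(t)$ be the mean of $\log|\phi|$ on the curve at signed distance $t$ from the core. Then $(\mu'\cosh t)'=-k\cosh t$, so
\[
\mu(t)+\mu(-t)-2\mu(0)=-2k\log\cosh t.
\]
This bounds the width of the collar in terms of $L$.
\end{rmk}

\begin{rmk}\label{rmk:cantor}
Theorem \ref{thm:abelian} is false if both (a) and (b) are omitted. The example rests on the classical removability of Cantor sets of zero length; compare \cite{ab50}.

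Let $s_\pm(z)=\pm\frac12+\frac z5$. For a word $w$ in the letters $\pm$, let $s_w$ be the corresponding composition and put $D_w=s_w(\Delta_1)$. Let $\Omega_n$ be the sphere minus the $2^n$ discs $D_w$ with $|w|=n$. Form $X_n$ by gluing a copy of $(\C/10\Z[i])\setminus\Delta_1$ to each boundary circle, using the map $z\mapsto s_w(1/z)$.

The circles $\partial D_w$ with $1\le|w|\le n$ cut $X_n$ into pieces of three fixed conformal types. So $X_n$ is uniformly quasiconformal to a hyperbolic surface with a pants decomposition whose curves all have length $1$. By the collar lemma and Wolpert's inequality, the $X_n$ are uniformly thick. Each circle $\partial D_w$ is the core of an embedded annulus of fixed modulus, so it has bounded hyperbolic length.

Let $\omega$ be a holomorphic $1$-form on $X_n$ with $|\omega|\le L$. All these circles separate $X_n$, so $\omega=dF$ on $\Omega_n$ for a holomorphic function $F$. On each boundary circle, $F$ is within $CL$ of a constant. These circles have total Euclidean length $2\pi(2/5)^n$. For $n\ge2$ they stay a definite distance from $\partial D_+$, so Cauchy's formula gives $|F'|\le CL(2/5)^n$ on $\partial D_+$. This non-contractible curve thus has flat length at most $CL(2/5)^n$. Hence (i) and (ii) cannot both hold on all the $X_n$ with one value of $L$.
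\end{rmk}

\begin{rmk}
The obstruction in Remark \ref{rmk:cantor} depends on the complex structure, which Corollary \ref{cor:origami} allows to change. We do not know whether that corollary holds for all thick surfaces.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{ab50} L. Ahlfors and A. Beurling, \emph{Conformal invariants and function-theoretic null-sets}, Acta Math. 83 (1950).

\bibitem{alss21} M. Anastos, A. Lamaison, R. Steiner and T. Szab\'o, \emph{Majority colorings of sparse digraphs}, Electron. J. Combin. 28 (2021).

\bibitem{bbmst20} P. Balister, B. Bollob\'as, R. Morris, J. Sahasrabudhe and M. Tiba, \emph{Flat Littlewood polynomials exist}, Ann. of Math. 192 (2020).

\bibitem{bro88} R. Brooks, \emph{Injectivity radius and low eigenvalues of hyperbolic manifolds}, J. Reine Angew. Math. 390 (1988).

\bibitem{bmm26} P. Buser, E. Makover and B. Muetzel, \emph{Translation surfaces with large systoles}, J. Topol. Anal. 18 (2026).

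\bibitem{bs94} P. Buser and P. Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. 117 (1994).

\bibitem{cai26} Y. Cai, \emph{A note on surfaces with large systoles}, arXiv:2608.26660.

\bibitem{che15} B.-Y. Chen, \emph{Convergence of Riemannian surfaces and convergence of the Bergman kernel}, arXiv:1507.01056.

\bibitem{chmw24} T. Columbus, F. Herrlich, B. Muetzel and G. Weitze-Schmith\"usen, \emph{Systolic geometry of translation surfaces}, Exp. Math. 33 (2024).

\bibitem{don96} S. K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996).

\bibitem{doz26} B. Dozier, \emph{Translation surfaces with logarithmically growing systole}, arXiv:2611.21853.

\bibitem{fkm13} A. Fletcher, J. Kahn and V. Markovi\'c, \emph{The moduli space of Riemann surfaces of large genus}, Geom. Funct. Anal. 23 (2013).

\bibitem{gfl26} S. Guo, E. X. Fang and J. Lu, \emph{Vector balancing via directional total variation}, arXiv:2609.11189.

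\bibitem{hx26} H. Hedenmalm and S.-Y. Xie, \emph{Uniform Green packing and quantitative transversality on compact Riemann surfaces}, arXiv:2610.14990.

\bibitem{kl26} S. R. Karingula and S. Lovett, \emph{An elementary proof of the Koml\'os conjecture}, arXiv:2609.20979.

\bibitem{ks25} M. G. Katz and S. Sabourau, \emph{Logarithmic systolic growth for hyperbolic surfaces in every genus}, Proc. Amer. Math. Soc. 153 (2025).

\bibitem{ms91} H. Masur and J. Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. 134 (1991).

\bibitem{mir13} M. Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).

\bibitem{ohs10} T. Ohsawa, \emph{A tower of Riemann surfaces whose Bergman kernels jump at the roof}, Publ. Res. Inst. Math. Sci. 46 (2010).

\bibitem{raf07} K. Rafi, \emph{Thick-thin decomposition for quadratic differentials}, Math. Res. Lett. 14 (2007).

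\bibitem{rho93} J. A. Rhodes, \emph{Sequences of metrics on compact Riemann surfaces}, Duke Math. J. 72 (1993).

\bibitem{vas21} S. Vasudevan, \emph{Large genus bounds for the distribution of triangulated surfaces in moduli space}, arXiv:2108.07241.

\end{thebibliography}

\end{document}
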